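\documentclass[a4paper,twoside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\fF}{\mathfrak{F}}

\title{Floer foliations on surfaces: \\ \large Existence and uniqueness for every maximal isotopy}
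\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the translation-invariant foliations of $\R\times S^1\times\Sigma$ by graphs of solutions to Floer's equation, for any smooth time-periodic vector field on a closed oriented surface $\Sigma$ and any loop of complex structures. They are in bijection with the equivalence classes of maximal isotopies, in Le Calvez's sense, of the time-one map. This removes from a theorem of Connery-Grigg the assumptions that the system be Hamiltonian, non-degenerate and Floer regular, and that the binding orbits have index in $\{-1,0,1\}$. It also adds uniqueness and a converse. The foliations are always $C^1$ and not always $C^2$. As an application, we obtain a proof by holomorphic curves of Le Calvez's foliation theorem for smooth diffeomorphisms of closed surfaces, with trajectories that are transverse to the foliation and not only homotopic to transverse paths.
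\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines all the ways in which the mapping torus of a surface isotopy can be foliated by solutions of Floer's equation. Throughout, $\Sigma$ is a closed connected oriented surface and $S^1=\R/\Z$. We fix a smooth family of vector fields $V=(V_t)_{t\in S^1}$, generating an isotopy $\phi=(\phi_t)$, and a smooth family $J=(J_t)_{t\in S^1}$ of complex structures inducing the orientation. A \textit{solution} is a smooth map $u$ from $Z=\R\times S^1$ to $\Sigma$ such that
\begin{equation}\label{FE}
\partial_s u+J_t\big(\partial_t u-V_t(u)\big)=0 .
\end{equation}
Solutions carry the $C^\infty_{loc}$ topology. We write $u_s=u(s,\cdot)$, $u^\tau(s,t)=u(s+\tau,t)$ and $o=(0,0)\in Z$. The solutions which do not depend on $s$ are the $1$-periodic orbits of $\phi$.

A \textit{Floer foliation} is a set $\fF$ of solutions, invariant under the translations $u\mapsto u^\tau$, such that evaluation at any point of $Z$ is a homeomorphism $\fF\to\Sigma$. The graphs of its elements foliate $Z\times\Sigma$. Its \textit{binding} is the set of periodic orbits that it contains. Denote by $U_p$ the element of $\fF$ with $U_p(o)=p$, and put
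\[
\Psi_t(p)=U_p(0,t),\qquad I_\fF=(\Psi_t^{-1}\circ\phi_t)_{t\in[0,1]} .
\]
Then $\Psi$ is a loop of homeomorphisms, and $I_\fF$ is an isotopy from the identity to $\phi_1$. The question we address is the following.
\begin{quote}
Which sets of periodic orbits bind a Floer foliation, and how many foliations does each one bind?
\end{quote}

Connery-Grigg \cite[Theorem 1]{CG} constructed a Floer foliation with prescribed binding under four assumptions: $V$ is Hamiltonian; its Hamiltonian $H$ is non-degenerate; the pair $(H,J)$ is Floer regular; and the binding is maximal among the unlinked capped braids of orbits with Conley-Zehnder index in the `Morse range' $\{-1,0,1\}$. The isotopies $I_\fF$ obtained in this way are the torsion-low isotopies of Yan \cite{Ya18}, and \cite[Section 6.4]{CG} points out that the other maximal isotopies of Le Calvez's theory are not reached. We show that none of the four assumptions is needed.

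For an isotopy of homeomorphisms $I=(f_t)_{t\in[0,1]}$ from the identity to $\phi_1$, let $\Fix(I)$ be the set of points fixed by every $f_t$. The isotopy is \textit{maximal} if no point outside $\Fix(I)$ has a closed trajectory which is contractible in $\Sigma\setminus\Fix(I)$. Two isotopies are \textit{equivalent} if they have the same fixed set and, for every other point, the two trajectories are homotopic with fixed endpoints in the complement of that set. Maximal isotopies are plentiful. By B\'eguin-Crovisier-Le Roux \cite[Corollary 1.3]{BCL}, for any $I_0$ there is a maximal $I$ with $\Fix(I_0)\subseteq\Fix(I)$ whose trajectories are homotopic to those of $I_0$ in $\Sigma\setminus\Fix(I_0)$; see also \cite{HRS16} for diffeomorphisms.

Given a maximal $I$, let $X$ be the set of orbits of $\phi$ through the points of $\Fix(I)$. It may be infinite. Let $\psi_t=\phi_t\circ f_t^{-1}$, and call a loop $a$ in $\Sigma$ \textit{unlinked} if $t\mapsto\psi_t^{-1}(a(t))$ is a contractible loop in $\Sigma\setminus\Fix(I)$. We speak of the \textit{one-point case} when $\Sigma=S^2$ and $\Fix(I)$ is a single point.

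\begin{mainthm}\label{Thm1}
For every $\Sigma$, $V$ and $J$ as above, $\fF\mapsto I_\fF$ induces a bijection from the set of Floer foliations onto the set of equivalence classes of maximal isotopies from the identity to $\phi_1$. The Floer foliation $\fF$ corresponding to $I$ projects to an oriented singular foliation of $S^1\times\Sigma$ with the following properties.
\begin{enumerate}
\item The singular leaves are the graphs of the orbits in $X$.
\item The regular leaves are parametrized by the maps $\check u(s,t)=(t,u(s,t))$ with $u\in\fF\setminus X$. Outside the one-point case, $\fF\setminus X$ is the set of \emph{all} solutions with bounded derivative whose loops $u_s$ are unlinked.
\item The vector field $\partial_t\oplus V$ is positively transverse to the regular leaves: $(\partial_t\oplus V,\partial_s\check u,\partial_t\check u)$ is everywhere a positive basis.
\end{enumerate}
\end{mainthm}

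In particular, the possible bindings do not depend on $J$. The description in item 2 holds in the one-point case after adding a winding condition near the binding (Definition \ref{Def:M}). When $|X|>\chi(\Sigma)$, the bound on the derivative is automatic. Since $V$ need not preserve area, there may be no action functional, and regular leaves may be tori or may have infinite energy.

Foliations of this kind originate in the finite energy foliations of Hofer-Wysocki-Zehnder \cite{HWZ03}. Bramham constructed them for area-preserving disk maps \cite{Br15}, and the survey \cite[Section 3]{BH12} describes his results on foliations of the disk with a prescribed spanning orbit. At an orbit of large index, our leaves are singled out by their winding, as are Hryniewicz's fast planes \cite{Hr12}. Le Calvez obtained finite-dimensional counterparts from generating functions, on the torus \cite{LeC99} and on the disk \cite{LeC16}, using a decomposition dominated by linking numbers.

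Our second theorem extends the construction of a transverse isotopy in \cite[Theorem 2]{CG}.

\begin{mainthm}\label{Thm2}
Let $\fF$ be the Floer foliation corresponding to a maximal isotopy $I$.
\begin{enumerate}
\item The map $(t,p)\mapsto\Psi_t(p)$ is $C^1$, each $\Psi_t$ is a $C^1$ diffeomorphism, and $Y(p)=\partial_sU_p(o)$ is a $C^1$ vector field vanishing exactly on $\Fix(I)$.
\item The trajectories of $I_\fF$ have velocity $-(\Psi_t^*J_t)Y$. The non-constant ones are therefore positively transverse to the orbits of $Y$.
\item Outside the one-point case, the loop $(\psi_t^{-1}\circ\Psi_t)$ is contractible in $\mathrm{Homeo}(\Sigma)$.
\end{enumerate}
\end{mainthm}

The loop $\Psi$ need not be $C^2$, even when $V$ is Hamiltonian (Section \ref{Sec:Example}). The exception in item 3 cannot be removed, because in the one-point case all maximal isotopies are equivalent, while they fall into two homotopy classes. For Hamiltonian systems we recover finite energy and a gradient structure.

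\begin{maincor}\label{Cor3}
Let $V$ be the vector field of any smooth Hamiltonian $H$, let $J$ be arbitrary, and let $I$ be any maximal isotopy homotopic to $\phi$ with fixed endpoints. Then $\Psi$ is contractible, and the action of the loops $U_p(0,\cdot)$ defines a $C^1$ function $A$ on $\Sigma$ with $Y=-\nabla A$ for a continuous Riemannian metric. Every element of $\fF$ has energy at most $\max A-\min A$. If $X$ is finite, then every element of $\fF$ converges at both ends to orbits in $X$.
\end{maincor}

For non-degenerate $H$, this applies to every maximal unlinked capped braid, whatever the indices of its strands.

Le Calvez's theorem \cite{LeC05} associates to a maximal isotopy of homeomorphisms a topological foliation such that each trajectory is \emph{homotopic} to a transverse path. Question 1 of \cite{CG} asks whether all trajectories can be made transverse at once by composing with a contractible loop. Theorem \ref{Thm2} answers this when the time-one map is smooth.

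\begin{maincor}\label{Cor4}
Let $I$ be a maximal isotopy from the identity to a smooth diffeomorphism of $\Sigma$. There are a $C^1$ vector field $Y$ vanishing exactly on $\Fix(I)$, and a loop of homeomorphisms $\theta$ based at the identity and fixing $\Fix(I)$, such that every non-constant trajectory of $\theta^{-1}\circ I$ is positively transverse to $Y$. Outside the one-point case, $\theta$ is contractible.
\end{maincor}

We do not settle that question for homeomorphisms that are not smooth.

The proof uses no Floer homology, and it relies neither on the foliations of \cite{CG} nor on Le Calvez's theorem. We consider all unlinked solutions at once, and prove that one passes through each point and that no two meet. The first step is a version of Gromov's filling by spheres \cite{Gr85}. The second starts from the monotonicity of linking numbers, which is also the basic tool of \cite{HWZ95,CG}. Away from the binding it uses a Poincar\'e-Bendixson argument of the type found by Fiedler and Mallet-Paret \cite{FMP89} and carried over to Cauchy-Riemann equations in the plane by van den Berg, Muna\`o and Vandervorst \cite{BMV16}. The main difficulty is near the binding, where a solution may drift along a continuum of degenerate orbits and no asymptotic formula is available. There we use a Harnack inequality and a Liouville theorem for ratios of solutions.

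\subsection{Structure of this paper}
Sections \ref{Sec:Top} and \ref{Sec:Floer} contain the topological and analytic tools. Section \ref{Sec:Exist} constructs an unlinked solution through each point, and Section \ref{Sec:Cross} shows that these solutions are disjoint. The results above are deduced in Section \ref{Sec:App}. The appendices give an a priori estimate for the cases $|X|\le\chi(\Sigma)$, and the example limiting the regularity.

\section{Maximal isotopies and linking}\label{Sec:Top}

This section fixes our topological language. Let $I$ be a maximal isotopy, with $\psi$ and $X$ as above, and set
\[
X_0=\Fix(I),\qquad M=\Sigma\setminus X_0,\qquad a^\flat(t)=\psi_t^{-1}(a(t)).
\]
We use the same notation $u^\flat$ for maps defined on $Z$. A Riemannian metric on $\Sigma$ is fixed, with distance $d$, and $B$ always denotes a small open metric disk.

\subsection{Unlinked loops}
For $x\in X$ the loop $x^\flat$ is constant. Maximality says that \emph{no periodic orbit is unlinked}. An isotopy $I'$ with the same fixed set and with loop $\psi'$ is equivalent to $I$ exactly when the loops $t\mapsto\psi'_t(p)$, $p\in M$, are unlinked. In that case $I$ and $I'$ have the same unlinked loops. On the sphere $X\neq\emptyset$, by the Lefschetz theorem. Hence the universal cover of every component of $M$ is a plane.

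\begin{lemma}\label{Lem:Top}
Let $a$ be a loop in $M$.
\begin{enumerate}
\item Suppose that $a$ lies in a disk $B$, and that $X_0\not\subset B$ if $\Sigma=S^2$. If $a$ is contractible in $M$, then it is contractible in $B\cap M$.
\item Let $Q_1\subseteq Q_2\subseteq\cdots$ be finite subsets of $X_0$ with dense union. If $a$ is contractible in every $\Sigma\setminus Q_n$, then it is contractible in $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a compact connected subsurface $N$ containing $a$, inside $B\cap M$ in the first case and inside $M$ in the second. Add to $N$ the components of $\Sigma\setminus N$ which are disks disjoint from $X_0$. In the first case these lie in $B$. Now $N$ has no complementary disk in $M$, nor, in the second case, in $\Sigma\setminus Q_n$ for large $n$. So $\pi_1(N)$ injects into the fundamental group of that surface, and $a$ is contractible in $N$.
\end{proof}

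\subsection{Linking numbers}
Two maps with the same domain are called \textit{disjoint} if their graphs are disjoint; otherwise they \textit{meet}. For disjoint loops $a,b$ in an oriented plane, let $\ell(a,b)=\wind(a-b)$. This number is symmetric in $a$ and $b$, and invariant under orientation-preserving homeomorphisms. It is the algebraic number of coincidences of any two maps from the disk to the plane with boundary values $a$ and $b$.

For disjoint contractible loops $a,b$ in $M$, let $L(a,b)$ be the algebraic number of coincidences of two such maps into $M$. If the loops lie in one component of $M$ and $\tilde a,\tilde b$ are lifts to its universal cover, then
\begin{equation}\label{Eq:Sum}
L(a,b)=\sum_\gamma\ell(\tilde a,\gamma\tilde b),
\end{equation}
where $\gamma$ runs over the deck transformations and only finitely many terms are non-zero. If $a$ and $b$ are both contractible in $B\cap M$, then $L(a,b)$ is the number $\ell(a,b)$ computed in $B$.

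\section{Elements of Floer theory without energy}\label{Sec:Floer}

We first recall the local theory of \eqref{FE}. We then prove the two estimates which will replace the asymptotic analysis at non-degenerate orbits. We write $\dbar=\partial_s+\mathrm i\partial_t$. Complex-valued functions in differential inequalities are of class $W^{1,4}_{loc}$.

\subsection{Positivity of intersections}\label{Sec:Pos}
A \textit{tube} around a smooth loop $a$ is a smooth family $w=(w_t)_{t\in S^1}$ of $J_t$-holomorphic coordinates centred at $a(t)$, with values in a fixed disk of $\C$. Tubes exist because isothermal coordinates depend smoothly on parameters \cite{ES70}. We always shrink the disk slightly, so that the coefficients below have bounded derivatives. In a tube, \eqref{FE} reads
\[
\dbar\, w(u)=F(t,w(u))
\]
with $F$ smooth. By elliptic regularity, the solutions with $|du|\le K$ form a compact set. The difference $\zeta=w(v)-w(u)$ of two solutions satisfies
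\begin{equation}\label{Eq:Diff}
\dbar\zeta=S\zeta,\qquad S=\int_0^1 d_2F\big(t,w(u)+r\zeta\big)\,dr,
\end{equation}
where $S$ is bounded and real linear.

The similarity principle (see \cite[Section 2.3]{McSa12}) says that a function with $|\dbar\zeta|\le C|\zeta|$ is locally the product of a holomorphic function and a continuous nowhere vanishing one. So, on a connected domain, either $\zeta\equiv0$ or the zeros of $\zeta$ are isolated and have positive degree. We use the following consequences.
\begin{itemize}
\item[(P1)] Distinct solutions meet at isolated points, and these persist under small perturbations. Thus the limits of two sequences of solutions, disjoint term by term, are disjoint or equal.
\item[(P2)] If $\zeta\not\equiv0$ is defined on a cylinder, then $\wind(\zeta_s)$ is defined outside a discrete set of $s$ and is non-decreasing. Its increments count the zeros of $\zeta$ with multiplicity. The same holds for $L(u_s^\flat,v_s^\flat)$ when $u\neq v$ are solutions with unlinked loops, and for $\ell(\tilde u_s,\tilde v_s)$ when $\tilde u\neq\tilde v$ are lifts of $u^\flat,v^\flat$.
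\item[(P3)] The function $m(s)=\int_0^1\log|\zeta(s,t)|\,dt$ is continuous and $|m'(s)-2\pi\wind(\zeta_s)|\le C$ outside that discrete set. This follows by integrating $\Real(\dbar\zeta/\zeta)$ over a circle.
\end{itemize}
Statements about winding numbers are always meant for those $s$ at which they are defined.

\begin{lemma}\label{Lem:Brody}
Let $X'$ be a finite set of periodic orbits with $|X'|>\chi(\Sigma)$. There is $K$ such that every solution on $[s-1,s+1]\times S^1$ which is disjoint from the orbits of $X'$ satisfies $|du|\le K$ on $\{s\}\times S^1$.
\end{lemma}
\begin{proof}
This is Brody's argument \cite{Bro78}. If the bound fails, rescaling produces a non-constant holomorphic map $\C\to(\Sigma,J_{t})$ for some $t$. By the persistence of intersections, it omits the points $x(t)$, $x\in X'$. Their complement is hyperbolic, which contradicts Liouville's theorem.
\end{proof}

\subsection{A Harnack inequality}

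\begin{lemma}\label{Lem:Harnack}
For every $K$ there is $C$ such that any two disjoint solutions $u,v$ on $Z$ with $|du|,|dv|\le K$ satisfy
\[
d\big(u(s,t),v(s,t)\big)\le C\,d\big(u(s,t'),v(s,t')\big)\qquad\text{for all }s,t,t'.
\]
\end{lemma}
\begin{proof}
The difference quotient of a holomorphic change of coordinates is smooth and nowhere zero. A partition of unity therefore gives a smooth function $\Lambda(t,p,q)$, defined for $p\neq q$, such that $\Lambda-\log|w_t(p)-w_t(q)|$ extends smoothly over $p=q$ in every tube. Put $G=\Lambda(t,u,v)$. Then $G-\log d(u,v)$ is bounded, and $G$ is bounded above.

Cover $Z$ by disks of a small fixed radius. On each of them, there are two possibilities. Either $d(u,v)$ is bounded below, and then $\Delta G$ is bounded. Or $u$ and $v$ lie in one of a fixed finite set of tubes, and $G$ differs from $\log|\zeta|$ by a function which is bounded in $C^2$. In the second case,
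\[
\Delta\log|\zeta|=\Real\big[(\partial_s-\mathrm i\partial_t)(\dbar\zeta/\zeta)\big]
\]
is the divergence of a bounded field, by \eqref{Eq:Diff}. Patching, we obtain $\Delta G=\operatorname{div}b+c$ on $Z$, with $b$ and $c$ bounded in terms of $K$.

Let $\bar G(s)$ be the mean of $G(s,\cdot)$. Averaging the last equation gives $\bar G(s)=O(1+s^2)$. The function
\[
\Gamma(s,t)=\frac1{2\pi}\log\big|1-e^{-2\pi(|s|+\mathrm it)}\big|
\]
lies in $W^{1,1}(Z)$ and has mean zero on circles, and $\Delta\Gamma$ is the Dirac mass at $o$ minus the uniform measure on $\{0\}\times S^1$. So $G_1=\nabla\Gamma*b+\Gamma*c$ is bounded in terms of $K$, and $G-\bar G-G_1$ is harmonic with mean zero on circles. This harmonic function is at most $O(1+s^2)$, so its $L^1$ norm on circles is $O(1+s^2)$. Its $k$-th Fourier coefficient is a combination of $e^{\pm2\pi ks}$, and hence vanishes. Thus $G-\bar G=G_1$, which proves the lemma.
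\end{proof}

\subsection{A Liouville theorem for ratios}
Suppose that $\dbar\zeta_j=S_j\zeta_j$ for $j=1,2$, with $S_j$ real linear and $\zeta_2$ nowhere zero. As in Bers' theory of pseudo-analytic functions \cite{Be53}, consider $f=\zeta_1/\zeta_2$. We have
\[
\zeta_2\,\dbar f=(S_1-S_2)\zeta_1+(\Imag f)\big(S_2(\mathrm i\zeta_2)-\mathrm iS_2\zeta_2\big),
\]
and therefore
\begin{equation}\label{Eq:Ratio}
|\dbar f|\le2\|S_2\|\,|\Imag f|+\|S_1-S_2\|\,|f| .
\end{equation}
If $|\dbar f|\le C|\Imag f|$, then the similarity principle applies to $f-c$ for \emph{every} real constant $c$. We also note the following compactness property. A locally uniformly bounded sequence with $|\dbar f_n|\le C|\Imag f_n|+\epsilon_n$, where $\epsilon_n\to0$ locally uniformly, is bounded in $W^{1,4}_{loc}$. A subsequence then converges locally uniformly to a function with $|\dbar f|\le C|\Imag f|$.

\begin{lemma}\label{Lem:Liouville}
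Let $f:(s_0,\infty)\times S^1\to\C$ be bounded and satisfy $|\dbar f|\le C|\Imag f|$. Then $\wind(f_s-c)\le0$ for all $s>s_0$ and all real $c$.
\end{lemma}
\begin{proof}
Otherwise there are $s_1$ and an interval $T\subset\R$ with $\wind(f_{s_1}-c)\ge1$ for all $c\in T$. Choose $s_n\to\infty$ such that the translates $f^{s_n}$ converge to a function $g$ on $Z$. Let $c$ be real with $g\not\equiv c$. By monotonicity,
\[
\wind(g_s-c)=\lim_n\wind(f_{s_n+s}-c)=\lim_{s'\to\infty}\wind(f_{s'}-c).
\]
The right side does not depend on $s$, so $g$ omits $c$. Taking such a $c$ in $T$, we see that $\wind(g_0-c)\ge1$. Hence $g$ is not constant, and so it omits every real number. But a loop which avoids $\R$ does not wind around a real number.
\end{proof}

\section{Constructing unlinked solutions}\label{Sec:Exist}

In this section we define a compact space of solutions attached to a maximal isotopy $I$, and show that its elements pass through every point. They are obtained as limits of spheres with long necks.

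\subsection{Normal forms}\label{Sec:Normal}
Let $g=(g_t)$ be a smooth loop of diffeomorphisms based at the identity. The substitution $u\mapsto g_t^{-1}u$ turns \eqref{FE} into the same equation for another smooth pair, which we again denote by $(V,J)$ when working in these coordinates. For a finite set $Q\subseteq X_0$, call $g$ \textit{adapted to $Q$} if $\psi^{-1}g$ fixes $Q$ and its other trajectories are contractible in $\Sigma\setminus Q$. In adapted coordinates, $V$ vanishes on $Q$. There are four cases. In the last three, we use the smooth dependence of uniformization on $J_t$.

\begin{itemize}
\item[(H)] $|X|>\chi(\Sigma)$. Let $Q\subseteq X_0$ be finite with $|Q|>\chi(\Sigma)$. The map $\phi_1$ is topologically, hence smoothly, isotopic to the identity relative to $Q$ \cite[Section 1.4]{FM12}. This provides a smooth loop $g$ such that $\psi^{-1}g$ fixes $Q$. The trajectories of a loop of homeomorphisms are central in the fundamental group, and $\pi_1(\Sigma\setminus Q)$ has trivial centre. So $g$ is adapted.

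\item[(T)] $\Sigma=\R^2/\Z^2$ and $X=\emptyset$. We choose $g$ so that $J_t$ is translation invariant. Thus $a+\nu(t)b$ is a $J_t$-holomorphic function of $(a,b)\in\R^2$, for a smooth loop $\nu$ in the upper half-plane. After composing with a loop of translations, $g$ is adapted to $Q=\emptyset$.

\item[(S2)] $\Sigma=\C\cup\{\infty\}$ and $X_0=\{0,\infty\}$. We choose $g$ so that $J_t=\mathrm i$ and both orbits are constant. After composing with a loop of rotations, $g$ is adapted to $Q=X_0$.

\item[(S1)] $\Sigma=\C\cup\{\infty\}$ and $X_0=\{\infty\}$. We choose $g$ so that $J_t=\mathrm i$ and the orbit is constant. The only fixed point of $\phi_1$ has Lefschetz index $2$, so it is degenerate. In the coordinate $w=1/z$, the linearized flow therefore has a non-zero periodic solution $e(t)$ with $e(0)\neq 0$. Replacing $w$ by $w/e(t)$, we arrange that \emph{the constant $1$ solves the linearized flow}. Then $|V|\le C(|\Imag w|+|w|^2)$ in the coordinate $w$ near $0$. In the coordinate $z$ this gives
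\begin{equation}\label{Eq:S1}
|V_t(z)|\le C(1+|\Imag z|).
\end{equation}
As $M$ is simply connected, we may replace $I$ by the equivalent isotopy $g^{-1}\phi$. So we assume from now on that $\psi=g$ in this case, and we take $Q=X_0$.
\end{itemize}

\begin{definition}\label{Def:M}
For large $K$, let $\cM_K$ consist of the orbits in $X$ together with the solutions $u$ such that $|du|\le K$ and, for all $s$,
\begin{itemize}
\item[(i)] the loop $u_s$ is unlinked;
\item[(ii)] if $u_s^\flat$ lies in a disk $B$ of radius at most $1/K$ centred on $X_0$, then it is contractible in $B\cap M$.
\end{itemize}
\end{definition}

Except in case (S1), condition (ii) follows from (i) for large $K$, by Lemma \ref{Lem:Top}. The sets $\cM_K$ are translation invariant and increase with $K$. By maximality, their only stationary elements are the orbits in $X$. They are also compact. Indeed, by (P1) a limit of elements of $\cM_K$ either belongs to $X$ or is disjoint from all orbits of $X$, and in the latter case it inherits (i) and (ii).

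\subsection{A solution through every point}

\begin{proposition}\label{Prop:Exist}
There is $K$ such that for every $p\in\Sigma$ some $u\in\cM_K$ satisfies $u(o)=p$.
\end{proposition}
\begin{proof}
We may assume that $p\in M$. Work in coordinates adapted to $Q$, as above. Let $J^\lambda$, $\lambda\in[0,1]$, be a smooth homotopy from a $t$-independent structure $J^0$ to $J^1=J$. In the cases (S1) and (S2) we take $J^\lambda=\mathrm i$. In case (T) we take the translation invariant structures given by $\nu^\lambda=(1-\lambda)\mathrm i+\lambda\nu$. Let $\kappa:\R\to[0,1]$ be a compactly supported cut-off function, equal to $1$ on $[-R,R]$, with derivatives bounded independently of $R$. On the sphere $\bar Z=Z\cup\{\pm\infty\}$, consider the problem
\begin{equation}\label{Eq:Cut}
\partial_su+J_t^{\lambda\kappa(s)}\big(\partial_tu-\lambda\kappa(s)V_t(u)\big)=0,\qquad u:\bar Z\to\Sigma\setminus Q,\qquad u(o)=p .
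\end{equation}
The local theory of Section \ref{Sec:Pos} applies to this equation. Constant maps to $Q$ solve the differential equation, and for $\lambda=0$ the constant $p$ solves \eqref{Eq:Cut}.

The set of $\lambda$ for which \eqref{Eq:Cut} has a solution is open. Indeed $\pi_2(\Sigma\setminus Q)=0$, so the linearization is a real Cauchy-Riemann operator on a trivial line bundle over $\bar Z$. It has index $2$ \cite[Appendix C]{McSa12}, and the non-zero elements of its kernel have no zeros. Together with evaluation at $o$ it is therefore an isomorphism, and the implicit function theorem applies. By (P1), this set of $\lambda$ is also closed as soon as $du$ is bounded on $\bar Z$ for fixed $R$.

\textit{Case (H).} The required bound follows by the argument of Lemma \ref{Lem:Brody}. So \eqref{Eq:Cut} has a solution for $\lambda=1$, and its loops are contractible in $\Sigma\setminus Q$. Apply this with $R=n$ and $Q=Q_n$, where $Q_1\subseteq Q_2\subseteq\cdots$ have dense union in $X_0$ and $|Q_1|>\chi(\Sigma)$. In the original coordinates, we obtain solutions $u_n$ of \eqref{FE} on $[-n,n]\times S^1$, with $u_n(o)=p$, such that the loops of $u_n^\flat$ are contractible in $\Sigma\setminus Q_n$.

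Apply Lemma \ref{Lem:Brody} to the orbits through $Q_1$. It shows that a subsequence converges to a solution $u$ on $Z$ with $|du|\le K$, where $K$ does not depend on $p$. By (P1), $u$ is disjoint from the orbits through $\bigcup Q_n$, and then from all orbits of $X$. Its loops are unlinked by Lemma \ref{Lem:Top}(2). So $u\in\cM_K$ if $K$ is large.

\textit{The other cases.} To a solution of \eqref{Eq:Cut} we associate a function $h:\bar Z\to\C$:
\[
\text{(T)}\quad h=a+\nu^{\lambda\kappa(s)}(t)\,b,\qquad\quad
\text{(S2)}\quad h=\log u,\qquad\quad
\text{(S1)}\quad h=u,
\]
where $(a,b)$ is any lift of $u$ to $\R^2$. In each case, $h$ is holomorphic near $\pm\infty$ and
\[
|\dbar h|\le C(1+|\Imag h|),
\]
with $C$ independent of $\lambda$, $R$, $p$ and the lift. In case (T), this holds because $|b|\le C|\Imag h|$ and $V$ is bounded. In case (S2) we even have $|\dbar h|\le C$. In case (S1) it is \eqref{Eq:S1}.

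Lemma \ref{Lem:Apriori} of the appendix now gives $C'=C'(C)$ with
\[
\max_W|h|\le C'\big(1+\min_W|h|\big)\qquad\text{on every }W=[\sigma-1,\sigma+1]\times S^1 .
\]
In case (T), we apply this to the lift with $(a,b)(\sigma,0)\in[0,1]^2$, and find that this lift is uniformly bounded on $W$. In case (S2) we apply it to $h-h(\sigma,0)$, and in case (S1) to $h$ itself. In both cases we find that $u$ or $1/u$ is uniformly bounded on $W$. Interior estimates give $|du|\le K$ on $Z$, independently of $\lambda$, $R$ and $p$.

For fixed $R$ and $p$, the same inequality and the maximum principle bound $h$ on all of $\bar Z$, once $h(o)$ is fixed. So $du$ is bounded on $\bar Z$, and \eqref{Eq:Cut} has a solution for $\lambda=1$. Letting $R\to\infty$, we obtain a solution of \eqref{FE} through $p$. It is disjoint from the orbits of $X$ by (P1), and its loops are unlinked. In case (S1), the second assertion of Lemma \ref{Lem:Apriori} passes to the limit and gives (ii), after increasing $K$.
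\end{proof}

\section{Unlinked solutions do not meet}\label{Sec:Cross}

Fix a large $K$ and write $\cM=\cM_K$. The purpose of this section is to prove the following.

\begin{proposition}\label{Prop:Cross}
Distinct elements of $\cM$ are disjoint.
\end{proposition}

Suppose that $u\neq v$ meet. Then neither belongs to $X$. By (P2), the function $L(s)=L(u_s^\flat,v_s^\flat)$ is non-decreasing and non-constant. So either $L\ge1$ near $+\infty$, or $L\le-1$ near $-\infty$. The substitution $(s,t)\mapsto(-s,-t)$ exchanges these alternatives. It replaces $(V_t,J_t,\psi_t)$ by $(-V_{-t},J_{-t},\psi_{-t})$, and it preserves maximality and Definition \ref{Def:M}. After a translation, we may therefore assume that $L(0)$ is defined and
\begin{equation}\label{Eq:Linked}
L(s)\ge1\qquad\text{for }s\ge0 .
\end{equation}
We show first that $u$ and $v$ must approach $X$ as $s\to\infty$, and then that they cannot.

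\subsection{Limits away from the binding}
Let $\widetilde M\cong\R^2$ be the universal cover of the component of $M$ which contains $u^\flat$ and $v^\flat$, with projection $\pi$. Let $\tM$ be the space of all lifts $\tilde a:Z\to\widetilde M$ of the maps $a^\flat$, $a\in\cM\setminus X$, with the topology of locally uniform convergence. Translations and deck transformations act on it.

\begin{lemma}\label{Lem:Limit}
Let $\tilde y,\tilde z\in\tM$. Suppose that $\gamma_n\tilde y^{s_n}\to\tilde a$ and $\gamma_n\tilde z^{s_n}\to\tilde b$ in $\tM$, where $s_n\to\infty$ and the $\gamma_n$ are deck transformations. Then either $\tilde a=\tilde b$, or they are disjoint and $\ell(\tilde a_s,\tilde b_s)=\lim_{s'\to\infty}\ell(\tilde y_{s'},\tilde z_{s'})$.
\end{lemma}
\begin{proof}
If $\tilde a\neq\tilde b$, the formula holds by monotonicity whenever its left side is defined. So the left side is constant, and (P2) shows that $\tilde a$ and $\tilde b$ are disjoint.
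\end{proof}

\begin{lemma}\label{Lem:Proper}
Let $D\subset\widetilde M$ be compact. The set of $\tilde a\in\tM$ such that $\tilde a_0$ meets, or has non-zero linking number with, some loop in $D$ is relatively compact in $\tM$.
\end{lemma}
\begin{proof}
Enlarge $D$ to a closed disk. For $\tilde a$ as in the statement, the image of every null-homotopy of $\tilde a_0$ intersects $D$. Take a sequence $\tilde a_n$ of such elements, with $a_n\to a$ in $\cM$. Suppose that $a\in X$. By (ii), the loops $a_n^\flat(0,\cdot)$ are eventually contractible in $B\cap M$, for a disk $B$ disjoint from $\pi(D)$. This is impossible, so $a\notin X$.

For large $n$, the loops $a_n^\flat(0,\cdot)$ are then contracted by a short homotopy to $a_0^\flat$ followed by a fixed null-homotopy of $a_0^\flat$. The lifts of these contractions intersect $D$, so the points $\tilde a_n(o)$ stay in a compact set. Hence a subsequence of $\tilde a_n$ converges.
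\end{proof}

\begin{lemma}\label{Lem:PB}
The space $\tM$ contains no non-empty compact translation-invariant set.
\end{lemma}
\begin{proof}
Otherwise it contains a minimal one, $\mathcal K$. Any $\tilde a\in\mathcal K$ is recurrent and has dense orbit in $\mathcal K$. By Lemma \ref{Lem:Limit}, any two translates of $\tilde a$ are disjoint or equal. By (P1), the same then holds for any two elements of $\mathcal K$.

No $\tilde b\in\mathcal K$ is stationary, so $\tilde b$ is disjoint from $\tilde b^\tau$ for small $\tau\neq0$. In a tube, $\partial_sb$ solves a linear equation of the form \eqref{Eq:Diff}, and it is a limit of nowhere vanishing difference quotients. Since $\partial_sb\not\equiv0$, it has no zeros.

Recall that $\psi_0$ is the identity. Evaluation at $o$ embeds $\mathcal K$ in $\widetilde M$, and the velocity of the smooth curve $c(s)=\tilde a(s,0)$ is the restriction of a continuous nowhere vanishing vector field on the image of $\mathcal K$. So there is a short segment through $c(0)$ which $c$ crosses only transversally and in one direction. If $\tilde a$ is not periodic in $s$, then $c$ is injective. By the Jordan curve theorem, as in the Poincar\'e-Bendixson theorem, its successive crossings then move strictly monotonically along the segment. This contradicts recurrence. Hence $\tilde a$ is periodic.

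For each $t$, the curve $s\mapsto\tilde a(s,t)$ is now a Jordan curve, bounding a closed disk $D_t$. Give $S^1\times\widetilde M$ the smooth structure pulled back by the local homeomorphism $(t,q)\mapsto(t,\psi_t(\pi(q)))$ to $S^1\times\Sigma$. The boundary of the solid torus $\bigcup_t\{t\}\times D_t$ is smooth. It is transverse to the lift of $\partial_t\oplus V$, because $V-\partial_ta=-J\partial_sa$. The flow of this lift is the suspension of the lift of $I$ to $\widetilde M$. Its time-one map, or the inverse, therefore sends $D_0$ into itself, and has a fixed point by Brouwer's theorem. This gives a closed trajectory of $I$ which is contractible in $M$, contradicting maximality.
\end{proof}

\begin{lemma}\label{Lem:ToX}
Under \eqref{Eq:Linked}, all limit points of $u^s$ and of $v^s$ as $s\to\infty$ belong to $X$.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $u$. By \eqref{Eq:Sum} there are lifts with $\ell(\tilde u_0,\tilde v_0)\ge1$. By continuity and (P2), there is $\epsilon>0$ such that
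\begin{equation}\label{Eq:Open}
\ell(\tilde u_s,\tilde v_{s+\tau})\ge1\qquad\text{for }s\ge0,\ |\tau|<\epsilon .
\end{equation}
Suppose that $u^{s_n}\to a\notin X$ with $s_n\to\infty$. Choose $\gamma_n$ so that $\gamma_n\tilde u^{s_n}\to\tilde a$. By \eqref{Eq:Open} and Lemma \ref{Lem:Proper}, we may assume that $\gamma_n\tilde v^{s_n}\to\tilde b\in\tM$.

By Lemma \ref{Lem:Limit}, for each $\tau\in\R$ the maps $\tilde a$ and $\tilde b^\tau$ are disjoint or equal. They are equal for at most one value $\tau_0$, since $\tilde b$ is not periodic by Lemma \ref{Lem:PB}. For $\tau\neq\tau_0$, the number $\ell(\tilde a_s,\tilde b_{s+\tau})$ is independent of $s$ and locally constant in $\tau$. By \eqref{Eq:Open} it is positive when $|\tau|<\epsilon$. Hence it is positive for all $\tau>0$, or for all $\tau<0$.

In the first case $\tilde b_s$ links $\tilde a_0$ for all $s>0$. In the second, $\tilde a_s$ links $\tilde b_0$ for all $s>0$. By Lemma \ref{Lem:Proper}, the forward orbit of $\tilde b$ or of $\tilde a$ is relatively compact. Its limit set contradicts Lemma \ref{Lem:PB}.
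\end{proof}

\subsection{Proof of Proposition \ref{Prop:Cross}}
Suppose that $u^{s_n}\to x$ and $v^{s_n}\to x'$, with $s_n\to\infty$. Then $x,x'\in X$ by Lemma \ref{Lem:ToX}. Moreover $x=x'$, since otherwise (ii) would give $L(s_n)=0$. We compare the distance between $u$ and $v$ with their distance to $X$. Set
\[
\delta(s)=d\big(u(s,0),X_0\big),\qquad
\rho(s)=\frac{\max_t d\big(u(s,t),v(s,t)\big)}{\delta(s)},
\]
and choose $x_{(s)}\in X$ with $d(u(s,0),x_{(s)}(0))=\delta(s)$.

Around each $x\in X$, choose a tube $w$ and a disk $B$ centred at $x(0)$, of radius at most $1/K$, such that $\psi_t(B)$ lies in the domain of $w_t$. After multiplying $w_t$ by a suitable $e^{2\pi\mathrm ikt}$, we have $\wind(w(a)-w(b))=\ell(a^\flat,b^\flat)$ for all disjoint loops $a,b$ with $a^\flat,b^\flat$ in $B$. Since $X$ is compact, finitely many of these pairs $(w,B)$ suffice for the following: for every large $s$, one of the disks $B$ contains $x_{(s)}(0)$ and the images of $[s,s+1]\times S^1$ under $u^\flat$ and $v^\flat$. In the corresponding tube, (ii) and \eqref{Eq:Linked} give
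\begin{equation}\label{Eq:Winds}
\wind\big(w(v_s)-w(x_{(s)})\big)=0,\qquad
\wind\big(w(v_s)-w(u_s)\big)=L(s)\ge1 .
\end{equation}
The constants below depend on these finitely many tubes and on $K$.

\medskip
\textit{Step 1: $\rho$ is bounded for large $s$.} Put $\xi=w(u_s)-w(x_{(s)})$ and $\eta=w(v_s)-w(x_{(s)})$. If $|\eta|>|\xi|$ on the whole circle, then $\eta-\xi$ has the same winding number as $\eta$, contrary to \eqref{Eq:Winds}. So $|\eta|\le|\xi|$ at some point. Lemma \ref{Lem:Harnack}, applied to the disjoint pairs $(u,x_{(s)})$ and $(v,x_{(s)})$, gives $|\xi|,|\eta|\le C\delta(s)$ on the whole circle. Hence $\rho(s)\le C$.

\medskip
\textit{Step 2: choice of base points.} By (P3) and \eqref{Eq:Winds}, the mean of $\log d(u,v)$ over a circle drops by at most a constant on each interval $[s,s+1]$ with $s$ large. As $\delta$ is bounded, $\rho(s)\ge e^{-C_1s}$ for some $C_1$ and all large $s$. Let $\rho^*(s)=\sup_{s'\ge s}\rho(s')$, which is finite by Step 1. The lower bound forces $\rho^*(k-1)\le e^{C_1+1}\rho^*(k)$ for infinitely many integers $k>0$. For each such $k$, choose a point of $[k,\infty)$ at which $\rho\ge\rho^*(k)/2$. We obtain $s_n\to\infty$ and $C_2$ with
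\begin{equation}\label{Eq:Pick}
\rho(s)\le C_2\,\rho(s_n)\qquad\text{for all }s\ge s_n-1 .
\end{equation}

\medskip
\textit{Step 3: passage to the limit.} After taking a subsequence, $u^{s_n}$, $v^{s_n}$ and $x_n=x_{(s_n)}$ all converge to one orbit $x\in X$. Use a tube $w$ around $x$, normalized as above, and define
\[
\xi_n=w(u^{s_n})-w(x_n),\qquad
\zeta_n=w(v^{s_n})-w(u^{s_n}),\qquad
f_n=\frac{\zeta_n}{\rho(s_n)\,\xi_n}.
\]
For each $R$, these functions are defined on $[-1,R]\times S^1$ when $n$ is large. Lemma \ref{Lem:Harnack} gives, with $C$ independent of $R$,
\[
|\xi_n(s,t)|\ge C^{-1}d\big(u(s_n+s,0),x_n(0)\big)\ge C^{-1}\delta(s_n+s),
\qquad |\xi_n(0,t)|\le C\delta(s_n).
\]
By \eqref{Eq:Pick}, $|f_n|$ is therefore bounded independently of $n$ and $R$, while $\max_t|f_n(0,t)|$ is bounded away from zero.

Both $\xi_n$ and $\zeta_n$ solve equations of the form \eqref{Eq:Diff}, and both coefficients converge locally uniformly to $d_2F(t,0)$. By \eqref{Eq:Ratio}, a subsequence of $f_n$ converges to a bounded function $f\not\equiv0$ on $(-1,\infty)\times S^1$ with $|\dbar f|\le C|\Imag f|$. On circles, $\xi_n$ has winding number $0$ by (ii), and $\zeta_n$ has winding number at least $1$ by \eqref{Eq:Linked}. So $\wind(f_s)\ge1$ on every circle where $f$ has no zero. This contradicts Lemma \ref{Lem:Liouville} and proves Proposition \ref{Prop:Cross}. \qed

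\section{Application: Positively transverse foliations}\label{Sec:App}

We first prove that every Floer foliation is $C^1$. We then deduce the results of the introduction.

\subsection{Regularity}
Let $\fF$ be any Floer foliation. It is compact and translation invariant, so its elements satisfy a common bound $|du|\le K$.

\begin{proposition}\label{Prop:C1}
The map $p\mapsto U_p$ is of class $C^1$ with values in the $C^k$ maps on any compact subcylinder of $Z$, for every $k$. For $0\neq e\in T_p\Sigma$, its derivative $\xi_e$ is a nowhere vanishing section of $U_p^*T\Sigma$. It solves the linearization of \eqref{FE} and satisfies $|\xi_e(s,t)|\le C|\xi_e(s,t')|$ for all $s,t,t'$.
\end{proposition}
\begin{proof}
Fix $p$ and a coordinate near $p$. Cover $\R$ by intervals over each of which $U_p$ stays in a tube. For distinct $q,q'$ near $p$, the difference $w(U_{q'})-w(U_q)$ has no zeros. Its winding number does not depend on $(q,q')$, since the space of pairs of distinct points of a disk is connected. By (P3) and Lemma \ref{Lem:Harnack}, the ratio $d(U_{q'},U_q)/|q'-q|$ is thus bounded above and below on each compact subset of $Z$, uniformly for $q,q'$ near $p$.

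Suppose that $q_n,q_n'\to p$ and $\lambda_n(q_n'-q_n)\to e$, with $\lambda_n>0$. By \eqref{Eq:Diff} and elliptic estimates, a subsequence of the functions $\lambda_n\big(w(U_{q_n'})-w(U_{q_n})\big)$ converges in $C^\infty_{loc}$. The limits in the various tubes define a section $\xi$ of $U_p^*T\Sigma$ with $\xi(o)=e$, which solves the linearized equation. If $e=0$, then $\xi=0$. Otherwise $\xi$ has no zeros and satisfies the stated inequality.

We claim that $\xi$ depends only on $e\neq0$. Let $\eta$ be another such limit and put $f=\eta/\xi$. Then $f(o)=1$, $\wind(f_s)=0$ and $|f(s,t)|\le C|f(s,t')|$. Also $|\dbar f|\le C|\Imag f|$ on $Z$, by \eqref{Eq:Ratio} applied in finitely many tubes covering $S^1\times\Sigma$.

Suppose that $f\not\equiv1$. By (P2), after possibly replacing $f(s,t)$ by $f(-s,-t)$, we have $\wind(f_s-1)\ge1$ for large $s$. As $\wind(f_s)=0$, the loop $f_s$ must intersect the segment $[0,1]$. So $|f|\le C$ for large $s$, contradicting Lemma \ref{Lem:Liouville}. This proves the claim, and we write $\xi=\xi_e$.

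Considering the three points $p$, $p+e/n$ and $p+(e+e')/n$ gives $\xi_{e+e'}=\xi_e+\xi_{e'}$. Positive homogeneity is clear, so $e\mapsto\xi_e$ is linear. Since both $q_n$ and $q_n'$ were allowed to vary, $p\mapsto U_p$ is strictly differentiable at every point. It is therefore $C^1$.
\end{proof}

\subsection{Proof of Theorems \ref{Thm1} and \ref{Thm2}}\label{Sec:Proof}

\textit{From foliations to isotopies.} Let $\fF$ be a Floer foliation. By Proposition \ref{Prop:C1}, $\Psi$ is a $C^1$ loop of $C^1$ diffeomorphisms and $Y$ is $C^1$. Translation invariance shows that $\sigma_s(p)=U_p(s,0)$ is the flow of $Y$ and that
\begin{equation}\label{Eq:Conj}
U_p(s,t)=\Psi_t(\sigma_s(p)).
\end{equation}
So the zeros of $Y$ correspond to the binding, and $\partial_su$ has no zeros for any other $u\in\fF$. For such $u$, subtracting the first vector from the third turns $(\partial_t\oplus V,\partial_s\check u,\partial_t\check u)$ into the positive basis $(\partial_t\oplus V,\partial_su,J\partial_su)$.

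Let $c$ be a trajectory of $I_\fF$. Differentiating $\Psi_t(c(t))=\phi_t(c(0))$ and using \eqref{FE} and \eqref{Eq:Conj}, we get
\[
d\Psi_t(\dot c)=V_t-\partial_t\Psi_t=-J_t\,d\Psi_t(Y).
\]
Hence $\Fix(I_\fF)$ is the zero set of $Y$, and $(\dot c,Y)$ is a positive basis along every other trajectory.

Suppose that one of these trajectories were closed and contractible in $\{Y\neq0\}$. It would lift to a closed curve in a plane, positively transverse to a nowhere vanishing vector field. After a small perturbation, that curve contains a simple closed positively transverse subloop. The disk it bounds is forward or backward invariant under the flow, and so contains a zero. This is absurd, so $I_\fF$ is maximal.

\medskip
\textit{Existence.} Let $I$ be maximal and let $K$ be large. By Proposition \ref{Prop:Cross}, evaluation at any point of $Z$ is injective on the compact space $\cM_K$. By Proposition \ref{Prop:Exist}, evaluation at $o$ is a homeomorphism onto $\Sigma$. By invariance of domain, so is evaluation at every other point. Thus $\cM_K$ is a Floer foliation with binding $X$. Its loops $t\mapsto\Psi_t(p)$, $p\in M$, are unlinked, so its isotopy is equivalent to $I$.

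A Floer foliation cannot be a proper subset of another one. Hence $\cM_K$ is the same for all large $K$, which gives the description in Theorem \ref{Thm1}(2).

\medskip
\textit{Uniqueness.} Let $\fF$ be a Floer foliation with $I_\fF$ equivalent to $I$. It suffices to show that $\fF\subseteq\cM_K$ for large $K$. The binding of $\fF$ is $X$, its elements have uniformly bounded derivative, and condition (i) holds by \eqref{Eq:Conj}. It remains to verify (ii) in case (S1).

In that case the only zero $\infty$ of $Y$ has index $2$, so $dY(e)=0$ there for some $e\neq0$. By \eqref{Eq:Conj}, $\xi_e(s,t)=d\Psi_t(e)$ is independent of $s$. It is therefore a periodic solution of the linearized flow of $V$. In the coordinate $w$ of Section \ref{Sec:Normal}, the constant $1$ is another one. Two solutions of a linear differential equation in the plane are either proportional or everywhere independent, so $\wind(\xi_e)=0$. Consequently the loop $t\mapsto w_t(\Psi_t(p))$ has winding number zero for some, and hence all, $p$ in a small punctured disk around $\infty$. By \eqref{Eq:Conj}, this is (ii).

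\medskip
\textit{The homotopy class of $\Psi$.} The loop $\theta=\psi^{-1}\Psi$ fixes $X_0$, and its other trajectories are contractible in $M$. Recall the homotopy type of the identity component of $\mathrm{Homeo}(\Sigma)$ (see \cite{Ha74}). It is simply connected in genus at least $2$. On the torus, its fundamental group is detected by evaluation at one point. On the sphere, it is detected by evaluation at three points, with values in the configuration space. The first two cases are thus immediate. On the sphere with $|X|\ge2$, evaluate at two points of $X_0$ and any third point: the resulting loop of configurations is contractible. So $\theta$ is contractible outside the one-point case. \qed

\subsection{Consequences for Hamiltonian isotopies}

\begin{proof}[Proof of Corollary \ref{Cor3}]
The one-point case cannot occur. Indeed, an orientation-preserving homeomorphism of the plane without fixed points has no recurrent points, by Brouwer's translation theorem, whereas $\phi_1$ preserves a finite area. Since $\psi$ is contractible, so is $\Psi$. A null-homotopy of $\Psi$ caps the loops $U_p(0,\cdot)$ continuously in $p$.

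We use the conventions $\omega(V_t,\cdot)=-dH_t$ and $\mathcal A_H=\int H_t\,dt-\int_{D^2}\omega$, and we let $A(p)$ be the action of the capped loop $U_p(0,\cdot)$. By Proposition \ref{Prop:C1}, $A$ is $C^1$ and
\[
\langle e,e'\rangle=\int_0^1\omega\big(\xi_e(0,t),J_t\,\xi_{e'}(0,t)\big)\,dt
\]
is a continuous Riemannian metric. The first variation of the action, together with \eqref{FE}, gives $dA(e)=-\langle e,Y\rangle$. The energy of $U_p$ is $\int_\R\langle Y,Y\rangle(\sigma_s(p))\,ds$, which is at most $\max A-\min A$. The limit sets of a gradient flow are connected sets of critical points, which gives the last assertion.
\end{proof}

Let $H$ be non-degenerate, and let $\hat X$ be a capped braid of periodic orbits which is maximal among the unlinked ones, in the sense of \cite{CG}. Its strands have capping disks with disjoint graphs. By isotopy extension, these disks extend to a disk of diffeomorphisms. Its boundary gives a contractible loop $\psi$ with $\psi_t(x(0))=x(t)$ for every strand $x$. If some other orbit $y$ had $y^\flat$ contractible in the complement of the points $x(0)$, then transporting the contraction would give a capping of $y$ disjoint from the others. So $\psi^{-1}\phi$ is maximal, and $\hat X$ binds a finite energy Floer foliation for every $J$.

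The braids treated in \cite[Theorem 1]{CG} are of this kind, by \cite[Section 6.4]{CG}. By uniqueness, the foliations constructed there coincide with ours. Outside the Morse range, a cylinder connecting two binding orbits need not be a leaf; it is one exactly when its loops are unlinked.

\subsection{Comparison to Le Calvez's theory}

\begin{proof}[Proof of Corollary \ref{Cor4}]
A smooth diffeomorphism isotopic to the identity is the time-one map of a smooth time-periodic vector field $V$. Choose any $J$, let $\fF$ be the Floer foliation corresponding to $I$, and put $\theta=\psi^{-1}\Psi$. Then $\theta^{-1}\circ I=I_\fF$, and Theorem \ref{Thm2} applies.
\end{proof}

Since $I_\fF$ is equivalent to $I$, the orbits of $Y$ form a transverse foliation for $I$ in the sense of \cite{LeC05}, up to the convention for orienting the leaves. For smooth diffeomorphisms of closed surfaces, Floer's equation therefore accounts for every maximal isotopy, and not only for the torsion-low Hamiltonian ones. Le Calvez's foliations depend on many choices, whereas this one is determined by $V$, $J$ and the class of $I$.

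\section{Appendices}

\subsection{An a priori estimate}
We prove the estimate used in Proposition \ref{Prop:Exist}. A \textit{window} is a set $W_\sigma=[\sigma-1,\sigma+1]\times S^1$.

\begin{lemma}\label{Lem:Apriori}
For every $C$ there is $C'$ with the following property. Let $h:Z\to\C$ be bounded and holomorphic outside a compact set, and suppose that $|\dbar h|\le C(1+|\Imag h|)$. Then for every $\sigma$,
\begin{enumerate}
\item $\max_{W_\sigma}|h|\le C'(1+\min_{W_\sigma}|h|)$;
\item if $|h|\ge C'$ on $\{\sigma\}\times S^1$, then $\wind(h_\sigma)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a compactly supported measurable $\beta:Z\to\C$ with $|\beta|\le C$, let $E_\beta$ be the real vector space of bounded solutions of $\dbar e=\beta\Imag e$. These extend to the sphere $\bar Z$. By the similarity principle, a non-zero element has no zeros on $\bar Z$, and so has winding number zero on circles. The operator has index $2$, so evaluation at any point is an isomorphism $E_\beta\to\C$.

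\medskip
\textit{Claim.} Suppose that $\max_W|e|\le A\min_W|e|$ for all $e\in E_\beta$ and all windows $W$. Then there is $A'=A'(A,C)$ such that, if $h$ is bounded and $|\dbar h-\beta\Imag h|\le C$, then on each window $|h-e|\le A'$ for some $e\in E_\beta$.

\medskip
Suppose not. Then there are $h_n$ and $\beta_n$ for which the finite numbers
\[
N_n=\sup_W\ \min_{e\in E_{\beta_n}}\ \max_W|h_n-e|
\]
tend to infinity. After translating, the window $W_0$ realizes at least half of this supremum. Put $f_n=(h_n-e_n)/N_n$, with $e_n\in E_{\beta_n}$ chosen so that $f_n(o)=0$. For each $k\in\Z$ there is $e_{n,k}\in E_{\beta_n}$ with $|f_n-e_{n,k}|\le1$ on $W_k$.

We have $|e_{n,0}(o)|\le1$, and $|e_{n,k\pm1}-e_{n,k}|\le2$ where the two windows overlap. By the hypothesis and induction on $|k|$, the $f_n$ are locally uniformly bounded. They satisfy $|\dbar f_n|\le C|\Imag f_n|+C/N_n$. So a subsequence converges to a function $f$ on $Z$ with
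\[
|\dbar f|\le C|\Imag f|,\qquad f(o)=0,\qquad \max_{W_0}|f|\ge1/2 .
\]
By (P2), after possibly reflecting $(s,t)\mapsto(-s,-t)$, we have $\wind(f_s)\ge1$ for large $s$.

Fix a large $k$. For large $n$, the function $f_n$ has non-zero winding number on some circle in $W_k$. On the other hand, $e_{n,k}$ vanishes identically or has winding number zero. So $|e_{n,k}|\le1$ at some point of that circle, and hence $|f_n|\le A+1$ on $W_k$. Thus $f$ is bounded for large $s$, contradicting Lemma \ref{Lem:Liouville}. This proves the claim.

For $\beta=0$, the space $E_\beta$ consists of the constants and the hypothesis of the claim holds with $A=1$. For general $\beta$ and $0\neq e\in E_\beta$, the function $\log e$ is bounded and $|\dbar\log e|\le C$. Applying the case $\beta=0$ to it shows that the hypothesis always holds, with $A=\exp(2A'(1,C))$.

Finally, let $h$ be as in the lemma and put $\beta=\operatorname{sgn}(\Imag h)\,\dbar h/(1+|\Imag h|)$. Then $\beta$ has compact support, $|\beta|\le C$ and $|\dbar h-\beta\Imag h|\le C$. So $|h-e|\le A'$ on $W_\sigma$ for some $e\in E_\beta$, and both assertions follow.
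\end{proof}

\subsection{The foliations need not be \texorpdfstring{$C^2$}{C2}}\label{Sec:Example}
Let $\Sigma$ have positive genus, let $m\ge2$, and put $\lambda=2\pi/(m-1)$. Choose $H$ and $J$ so that, in a Darboux coordinate $w$ near some point $0$,
\[
J_t=\mathrm i,\qquad H_t=-\frac\lambda2|w|^2-\frac1{m+1}\Real\big(e^{2\pi\mathrm it}\,\bar w^{\,m+1}\big).
\]
There, Floer's equation is $\dbar w=\lambda w+e^{2\pi\mathrm it}\bar w^{\,m}$. Apply \cite[Corollary 1.3]{BCL} to $\phi$ and the fixed point $0$. We obtain a maximal isotopy which fixes $0$ and whose trajectories are homotopic to those of $\phi$ in $\Sigma\setminus\{0\}$. Let $\fF$ be its Floer foliation. We show that $\Psi$ is not $C^m$.

The loops $t\mapsto\Psi_t(p)$ are contractible in $\Sigma\setminus\{0\}$, so for $p$ near $0$ they have winding number zero around $0$. By Proposition \ref{Prop:C1}, at $p=0$ the function $\log(e^{-\lambda s}\xi_e)$ is therefore single-valued and holomorphic on $Z$, and its real part has bounded oscillation on circles. It is thus constant. In the coordinate $w$, this gives $\Psi_t(p)=p+o(|p|)$ and $Y(p)=\lambda p+o(|p|)$.

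Let $a(p)=\int_0^1e^{-2\pi\mathrm it}\,\Psi_t(p)\,dt$. Since $\lambda+2\pi=m\lambda$, the first Fourier coefficient of Floer's equation reads
\[
da(Y)=m\lambda\,a+\bar p^{\,m}+o(|p|^m).
\]
Suppose that $a$ is $C^m$. If the lowest non-zero term $P$ of its Taylor expansion had degree $k<m$, this equation would give $k\lambda P=m\lambda P$. So $a=P+o(|p|^m)$ with $P$ homogeneous of degree $m$, possibly zero, and $da(Y)=m\lambda P+o(|p|^m)$. It follows that $\bar p^{\,m}=o(|p|^m)$, which is absurd.

The case $m=2$ shows that $C^1$ cannot be replaced by $C^2$ in Theorem \ref{Thm2}. For $m=3$ the orbit $0$ is non-degenerate and has index $1$. So infinite differentiability along the binding can fail even at an orbit in the Morse range.

\end{document}
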